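\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[A sharp multiplier theorem on Engel manifolds]{From confinement of waves to a sharp multiplier theorem on Engel manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

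\begin{abstract}
We prove a Mihlin--H\"ormander theorem with the optimal condition $s>d/2$, and the corresponding Bochner--Riesz result, for every sub-Laplacian on a compact Engel or even-contact manifold of dimension $d=4$ whose abnormal curves form a Riemannian foliation. The metric and the measure are arbitrary. With no hypothesis on the foliation, the estimate holds for multipliers with compactly supported Fourier transform. For small supports we also treat distributions of any step and dimension modelled on jet spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $d$, endowed with a smooth positive measure, an equiregular bracket-generating distribution $\cD$ and a smooth inner product on $\cD$. The associated sub-Laplacian $\opL$ is the self-adjoint operator with quadratic form $\int_M|\nabla_{\cD}f|^2$. Small balls of radius $r$ for the control distance $\varrho$ have measure comparable to $r^Q$, where $Q>d$ unless $\opL$ is elliptic.

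General theorems \cite{Ch,MaMe,DOS} show that $F(\sqrt\opL)$ is of weak type $(1,1)$ if $F$ satisfies a scale-invariant smoothness condition of order $s>Q/2$. Hebisch \cite{He} and M\"uller and Stein \cite{MuS} discovered that $s>d/2$ suffices on the Heisenberg groups, and Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that no order below $d/2$ suffices for any sub-Laplacian. The order $d/2$ has been reached on several $2$-step groups \cite{M1,MMu}, on complex spheres \cite{CoS,CCMS} and for Grushin operators \cite{CCM,DM}. Recently Han and Yang \cite{HY} reached it on the Engel group, which has step $3$.

All these operators have enough symmetry to allow a separation of variables. On the Grushin sphere, for instance, Casarino, Ciatti and Martini \cite{CCM} rely on uniform bounds for spherical harmonics. They point out the lack of a sharp theorem comparable in generality to the one for elliptic operators \cite{SeSo}, where the coefficients are arbitrary.

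Here we allow arbitrary smooth coefficients, in the presence of abnormal curves and in step higher than $2$. For equiregular structures both features first occur in dimension four. If $d=4$ and $\cD\neq TM$, as we always assume, there are two possibilities \cite{Mon}. Either $\cD$ is \emph{even-contact} (rank $3$, step $2$, $Q=5$), or $\cD$ is \emph{Engel} (rank $2$, step $3$, $Q=7$). The hyperplane field $\cD$, respectively $\cD+[\cD,\cD]$, has a characteristic line field $\cK\subseteq\cD$. Its integral curves are the abnormal curves, and singularities of waves may travel along them \cite{Sa,Le}. They form the \emph{abnormal foliation}, which is called \emph{Riemannian} if its holonomy preserves a transverse Riemannian metric.

This condition involves $\cD$ only. It holds when the leaves are the fibres of a circle bundle, and so for the Cartan prolongation of any compact contact $3$-manifold, which is the basic example of an Engel manifold. It also holds for the even-contact mapping torus of a contactomorphism preserving a Riemannian metric, where the leaves need not be closed.

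Fix a nonzero $\eta\in C_c^\infty((0,\infty))$, and write $L^2_s$ for the $L^2$ Sobolev space of order $s$ on $\RR$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $d=4$ and suppose that the abnormal foliation is Riemannian. Let $s>d/2$.
\begin{enumerate}[label=(\roman*)]
\item If $F$ is continuous and supported in $[1/4,1]$, then
\[
\sup_{t>0}\|F(t\sqrt\opL)\|_{L^1\to L^1}\le C_s\|F\|_{L^2_s}.
\]
\item If $F:[0,\infty)\to\CC$ is bounded, and continuous on $(0,\infty)$, then
\begin{equation}\label{eq:mh}
\|F(\sqrt\opL)\|_{L^1\to L^{1,\infty}}\le C_s\sup_{t\ge0}\|F(t\,\cdot)\,\eta\|_{L^2_s}.
\end{equation}
If the right-hand side is finite, $F(\sqrt\opL)$ is also bounded on $L^p$ for $1<p<\infty$.
\item If $p\in[1,\infty]$ and $\delta>(d-1)|1/2-1/p|$, the operators $(1-t\opL)_+^\delta$, $t>0$, are uniformly bounded on $L^p$.
\end{enumerate}
\end{theorem}

The threshold $d/2$ is optimal by \cite[Theorem 1.1]{MMN}. The hypothesis on the foliation is used only to follow waves for arbitrarily long times, and for bounded times it can be dropped.

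\begin{theorem}\label{thm:finite}
Let $d=4$, $s>d/2$ and $T\in(0,\infty)$. Then \eqref{eq:mh} holds, with a constant depending on $T$, for all bounded even continuous functions $F$ with $\supp\hat F\subseteq[-T,T]$.
\end{theorem}

The short-time part of the proof works in any step and dimension. We say that a nonabelian stratified group $G$, with Lie algebra $\fg=\fg_1\oplus\dots\oplus\fg_k$, is \emph{of jet type} if $\fg$ has an abelian ideal $\fa\supseteq[\fg,\fg]$ such that
\begin{equation}\label{eq:jet}
[X,\fa]=[\fg,\fg]\qquad\text{for all }X\in\fg_1\setminus\fa .
\end{equation}
The jet groups $J^{k-1}(\RR^n,\RR^m)$ \cite{Wa} are examples: $\fa$ consists of the $\RR^m$-valued polynomials on $\RR^n$ of degree less than $k$, on which $\RR^n$ acts by differentiation. So are their products with Euclidean spaces. By the normal forms of Engel and Darboux, Engel and even-contact distributions are locally isomorphic to those of $J^2(\RR,\RR)$ and $J^1(\RR,\RR)\times\RR$.

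\begin{theorem}\label{thm:jet}
Let $G$ be of jet type, with topological dimension $d$.
\begin{enumerate}[label=(\alph*)]
\item If $\cD$ is locally isomorphic to the horizontal distribution of $G$, then there is $T>0$ for which the conclusion of Theorem \ref{thm:finite} holds for all $s>d/2$.
\item All the conclusions of Theorem \ref{thm:main} hold for every homogeneous left-invariant sub-Laplacian on $M=G$.
\end{enumerate}
\end{theorem}

Part (b) contains the multiplier theorem of \cite{HY} and the case of the Heisenberg--Reiter groups $J^1(\RR^n,\RR^m)$ \cite{M1}. Our results stop short in two respects. We do not prove Theorem \ref{thm:main} for a general abnormal foliation, whose leaves may separate exponentially fast. On compact manifolds of step higher than $3$ we treat short times only.

\medskip

The proofs use no eigenfunctions. Although $\opL$ may have no symmetries, the distribution $\cD$ has many local ones. If $V$ is a vector field whose flow preserves $\cD$, then $[V,\opL]$ is of second order in the horizontal derivatives. Consequently, for a wave of frequency $\lambda$, the momentum associated with $V$ changes by $O(\lambda t)$ in time $t$, however large it is. We split a point mass into pieces according to their frequencies transverse to $\cD$. The approximate conservation laws confine each piece to a set whose small measure compensates for the large $L^2$ norm of the piece. A positive commutator estimate for the dilations then brings in the $L^2$ norm of the multiplier.

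Several of these ideas have a history. Right-invariant vector fields underlie the weighted estimates of \cite{He}, and our iterated commutators are in the spirit of Beals \cite{Be}. The splitting by transverse frequency is a version of those in \cite{M1,HY}, and \cite{HY} separates two potential wells by means of Agmon estimates. The argument of Section \ref{s:planch} is Mourre's \cite{Mou}.

\medskip

Section \ref{s:prel} fixes notation and collects standard facts. The confinement of waves is proved in Section \ref{s:waves}, and a Plancherel-type estimate in Section \ref{s:planch}. The two are combined in Section \ref{s:mult}.

We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if also $b\lesssim a$. An unadorned norm is an $L^2$ norm. The parameters $\lambda,t>0$ denote a frequency and a time, and $\Lambda=\lambda t$. A quantity is \emph{negligible} if it is $O(\Lambda^{-K})$ for every $K$, and a function is negligible on a set if its $L^2$ norm there is. Constants may depend on $T$ and on a small number $\epsilon>0$, but never on $\lambda$, $t$ or the base point.

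\section{Preliminaries}\label{s:prel}

\subsection{Groups of jet type}

Set $\fa_j=\fa\cap\fg_j$ and write $\fg_1=\fv\oplus\fa_1$, with $n=\dim\fv$. We identify $(x,y)\in\fv\times\fa$ with $\exp(y)\exp(x)$, and write $y=(y_1,\dots,y_k)$ with $y_j\in\fa_j$. Haar measure is Lebesgue measure, and $Q-d=\sum_j(j-1)\dim\fa_j$. The dilations $\delta_t$ are generated by
\[
E=x\cdot\partial_x+\sum_j j\,y_j\cdot\partial_{y_j}.
\]
Let $(Z_\alpha)$ be a basis of $\fg_1$ adapted to $\fv\oplus\fa_1$, viewed as left-invariant vector fields. These fields are homogeneous and commute with translations in $y$, so
\begin{equation}\label{eq:speed}
|Z_\alpha x|\lesssim1,\qquad |Z_\alpha y_j|\lesssim|x|^{j-1}.
\end{equation}
The field corresponding to $Y\in\fa_1$ is $(e^{\ad x}Y)\cdot\partial_y$. After Fourier transformation in $y$, with dual variable $\xi$, it becomes multiplication by $iP_\xi(x)(Y)$, where
\[
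P_\xi(x)=\sum_{j=1}^k\frac{\xi_j\circ(\ad x)^{j-1}}{(j-1)!}\in\fa_1^*.
\]
Put $|\xi|_R=\max_jR^{j-1}|\xi_j|$. The next lemma is our only use of \eqref{eq:jet}.

\begin{lemma}\label{lem:shell}
There is $c>0$ such that, for all $\xi$ and $R>0$, some $\rho\in[cR,R/2]$ satisfies $|P_\xi(x)|\gtrsim|\xi|_R$ for $\rho\le|x|\le2\rho$.
\end{lemma}
\begin{proof}
By \eqref{eq:jet}, $(\ad x)^{j-1}:\fa_1\to\fa_j$ is onto for $x\ne0$. By compactness, the $j$th term of $P_\xi(x)$ therefore has norm $\simeq|x|^{j-1}|\xi_j|$. Hence there is $K$ such that $|P_\xi(x)|\simeq|\xi|_{|x|}$ whenever one of these $k$ numbers is at least $K$ times each of the others. The values of $\log|x|$ for which this fails lie in at most $k^2$ intervals of length at most $2\log K$. If $c$ is small, $[cR,R]$ contains an interval $[\rho,2\rho]$ avoiding the corresponding radii. Finally $|\xi|_\rho\ge c^{k-1}|\xi|_R$.
\end{proof}

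\subsection{Sub-Laplacians}\label{ss:ops}

Besides $M$, we work on two model spaces: $G$, and the cylinder $\tM$ of Section \ref{ss:long}. Each has a horizontal frame $(Z_\alpha)$ and a reference measure. We consider the operators
\begin{equation}\label{eq:form}
\opL=\omega^{-1}\sum_{\alpha,\beta}Z_\alpha^*\,\omega g_{\alpha\beta}Z_\beta ,
\end{equation}
which are self-adjoint for the measure with density $\omega$. Here $g$ is real and symmetric, and we write $|Zv|_g^2=\sum g_{\alpha\beta}Z_\alpha v\overline{Z_\beta v}$. A family of such operators is \emph{bounded} if $g$ and $\omega$ are uniformly positive and bounded in $C^\infty$; on $G$ we also require them to be constant outside a fixed compact set. Our estimates are uniform over bounded families.

If $M$ is locally isomorphic to $G$, then finitely many charts, composed with left translations, provide for each $z\in M$ a chart sending $0$ to $z$. These charts are defined on a fixed neighbourhood of $0$, and in them $\opL$ has the form \eqref{eq:form} with uniform bounds.

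For an even function $m$ put $m_\lambda=m(\sqrt\opL/\lambda)$. Fix even functions $\psi,\tilde\psi\in C_c^\infty(\RR\setminus\{0\})$ with $\psi(\tau)=1$ for $1/8\le|\tau|\le2$ and $\tilde\psi=1$ on $\supp\psi$. By finite propagation speed \cite{Me}, the kernel of $m_\lambda$ is supported in $\{\varrho\le t\}$ if $\supp\hat m\subseteq[-\lambda t,\lambda t]$. Truncating $\hat\psi$, we see that, for $\lambda\ge1$ and all $K$,
\begin{equation}\label{eq:off}
\|\psi_\lambda f\|_{L^2(A)}+\|Z_\alpha\psi_\lambda f\|_{L^2(A)}\lesssim_K\lambda^{-K}\|f\|\quad\text{if }\varrho(A,\supp f)\gtrsim\lambda^{\epsilon-1}.
\end{equation}

Let $M$ be compact, or let $M=G$ with $\opL$ left-invariant. The measure is doubling, and the heat kernel and its horizontal gradient satisfy Gaussian bounds \cite{JS,FS}. We use three standard consequences (see \cite{DOS} and \cite[Theorem 6.1]{M2}), which hold uniformly in $\lambda>0$:
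\begin{gather}
\|m_\lambda\|_{1\to1}\text{ is bounded by a fixed Schwartz seminorm of }m,\label{eq:schw}\\
\|(\psi m)_\lambda\|_{1\to2}\lesssim(1+\lambda)^{Q/2}\|m\|_\infty,\label{eq:12}\\
\|\tilde\psi_\lambda\delta_z-\tilde\psi_\lambda\delta_{z'}\|_1\lesssim\lambda\varrho(z,z').\label{eq:lip}
\end{gather}
Here $\delta_z$ is the point mass at $z$. The last bound is dual to $\|\nabla_\cD\tilde\psi_\lambda\|_{\infty\to\infty}\lesssim\lambda$.

\subsection{Test functions}

Point masses can be replaced by smooth bumps.

\begin{lemma}\label{lem:test}
There is $c_0>0$ with the following property. Suppose that, for each $z\in M$, a function $f_z$ satisfies $\int f_z=1$ and $\lambda\int\varrho(z,\cdot)|f_z|\le c_0$. Then, for every smooth even $F$,
\[
\|(\psi F)_\lambda\|_{1\to1}\le2\sup_z\|(\psi F)_\lambda f_z\|_1 .
\]
\end{lemma}
\begin{proof}
The operator $S=(\psi F)_\lambda$ satisfies $S=S\tilde\psi_\lambda$ and $\|S\|_{1\to1}=\sup_z\|S\delta_z\|_1<\infty$. If $c_0$ is small, \eqref{eq:lip} gives $\|S\delta_z-Sf_z\|_1\le\frac12\|S\|_{1\to1}$.
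\end{proof}

On $G$ fix a real function $\varphi(x,y)=\varphi_0(x)\prod_j\varphi_j(y_j)$. Here $\varphi_0\in C_c^\infty$ has integral $1$, and each $\hat\varphi_j\in C_c^\infty$ equals $1$ on the unit ball. After a dilation, $\int\varrho(0,\cdot)|\varphi|$ is as small as we wish. Let $\chi$ be a cutoff with small support, equal to $1$ near $0$. For $r=2^i/\lambda\le1$, where $i\ge0$ is an integer, put
\[
\varphi^r(x,y)=\lambda^dr^{d-Q}\varphi(\lambda x,\lambda y_1,\lambda r^{-1}y_2,\dots,\lambda r^{1-k}y_k).
\]
Then $\varphi^{1/\lambda}=\lambda^Q\varphi\circ\delta_\lambda$. So, for large $\lambda$ and in a chart centred at $z$, we may take for $f_z$ a bounded multiple of $\chi\varphi^{1/\lambda}$.

Set $f^r=\varphi^r-\varphi^{2r}$ if $r\le1/2$, and $f^r=\varphi^r$ for the last value of $r$. Thus $\varphi^{1/\lambda}=\sum_rf^r$, with $O(\log\lambda)$ terms, and
\begin{equation}\label{eq:size}
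\|f^r\|+\|Ef^r\|\lesssim\lambda^{d/2}r^{(d-Q)/2}.
\end{equation}
Each $f^r$ is supported in $\{|x|\lesssim1/\lambda\}$. If $r\le1/2$, its Fourier transform in $y$ is supported where
\begin{equation}\label{eq:spec}
|\xi|\lesssim\lambda^k\qquad\text{and}\qquad\max_{j\ge2}\,(2r)^{j-1}|\xi_j|\ge\lambda .
\end{equation}

\section{Uniform bounds for waves}\label{s:waves}

In this section $\lambda$ is large, $t\gtrsim1$ and $\Lambda\le\lambda^3$. We study the wave
\[
U(\sigma)=\cos(\sigma\sqrt\opL)\psi_\lambda f,\qquad|\sigma|\le t,
\]
with energy density $e=t^{-2}|U|^2+|\partial_\sigma U|^2+|ZU|_g^2$. We say that the energy is negligible on a set if the integral of $e$ over that set is negligible for all $|\sigma|\le t$.

\subsection{Conservation laws and barriers}

Let $\cM$ denote the class of even functions $m$ supported in $\supp\psi$ with $\|m^{(j)}\|_\infty\lesssim_j\Lambda^j$ for all $j$. It is stable under multiplication by $\tau^2$. Both $U(\sigma)$ and $\lambda^{-1}\partial_\sigma U(\sigma)$ have the form $m_\lambda f$ with $m\in\cM$.

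A \emph{symmetry} is one of the fields $\partial_y$ on $G$, or one of the lifted contact fields on $\tM$ defined in Section \ref{ss:long}. Its flow preserves the distribution, and transforms the frame and the reference measure by factors which are bounded in $C^\infty$ for bounded times.

\begin{lemma}\label{lem:comm}
If $m\in\cM$ and $V_1,\dots,V_j$ are symmetries, then
\[
\|\ad_{V_1}\cdots\ad_{V_j}m_\lambda\|_{2\to2}\lesssim\Lambda^{j+1}.
\]
On $\tM$, moreover, $\|Z^I\ad_{V_1}\cdots\ad_{V_j}m_\lambda\|_{2\to2}\lesssim\lambda^{|I|}\Lambda^{j+1}$ for every word $Z^I$ in the $Z_\alpha$.
\end{lemma}
\begin{proof}
Let $S^i$ be the space with norm $\sum_{|I|\le i}\lambda^{-|I|}\|Z^Iv\|$, and let $S^{-1}$ be the dual of $S^1$. For $a\in\RR^j$ near $0$, let $\opL_a$ be the conjugate of $\opL$ by the composition of the flows $e^{a_iV_i}$. It has order two in the $Z_\alpha$, with coefficients depending smoothly on $a$. So $a\mapsto1+\lambda^{-2}\opL_a$ is a smooth family of isomorphisms $S^1\to S^{-1}$, with bounds independent of $\lambda$. The inverses $J_a$ therefore have bounded $a$-derivatives of all orders, as operators on $L^2$.

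The operators $e^{ihJ_a}$, $h\in\RR$, are conjugate to unitary operators and are uniformly bounded. By Duhamel's formula, their $a$-derivatives of order $j$ are $O((1+|h|)^j)$. Now $m_\lambda=\beta(J_0)$, where $\beta\in C_c^\infty((0,1))$ satisfies $|\hat\beta(h)|\lesssim_K(1+|h|/\Lambda)^{-K}$. The first estimate follows by applying $\partial_{a_1}\cdots\partial_{a_j}$ to $\int\hat\beta(h)e^{ihJ_a}\,dh$ at $a=0$.

On $\tM$, the estimates of Rothschild and Stein \cite{RS} give $\|Z^Iv\|\lesssim\|(1+\opL)^{|I|/2}v\|$. Indeed their local estimates are stable under small changes of $g$ and $\omega$, so by compactness they are uniform on all pieces of unit length of the cylinder, and can be summed. Hence $J_0$ maps $S^i$ to $S^{i+2}$ uniformly in $\lambda$, and so do the derivatives of $J_a$ at $a=0$. Write $m_\lambda=J_0^{|I|}m'_\lambda$ with $m'\in\cM$, and apply the Leibniz rule.
\end{proof}

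For a real cutoff $\vartheta$, integration by parts gives
\begin{equation}\label{eq:ims}
\int|Z(\vartheta v)|_g^2\,\omega=\operatorname{Re}\langle\opL v,\vartheta^2v\rangle+\int|Z\vartheta|_g^2|v|^2\,\omega .
\end{equation}
Suppose that $|Z\vartheta|\lesssim\lambda$ and that $m_\lambda f$ is negligible on $\supp\vartheta$ for all $m\in\cM$. Then \eqref{eq:ims} shows that the energy of $U$ is negligible in the interior of $\{\vartheta=1\}$. The next lemma says that a wave cannot cross such a region, or use it as a shortcut.

\begin{lemma}\label{lem:barrier}
Suppose that the energy is negligible on a set $\Sigma$. Let $\Phi$ be a bounded Lipschitz function with $|Z\Phi|_g\le1$ off $\Sigma$ and $|Z\Phi|_g\lesssim\Lambda$ on $\Sigma$. If the energy at time $0$ is negligible on $\{\Phi>0\}$, then the energy is negligible on $\{\Phi\ge t+1\}$.
\end{lemma}
\begin{proof}
Let $\Theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0\le\sigma\le t$ put $I(\sigma)=\int\Theta(\Phi-\sigma)\,e\,\omega$. The wave equation gives
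\[
I'\le t^{-1}I+\int\Theta'(\Phi-\sigma)\,(|Z\Phi|_g-1)\,e\,\omega\le t^{-1}I+C\Lambda\int_\Sigma e\,\omega .
\]
Apply Gronwall's inequality, and note that $U$ is even in $\sigma$.
\end{proof}

\subsection{Short times}

Let $\opL$ belong to a bounded family on $G$, and let $t=1$, so that $\Lambda=\lambda$.

\begin{proposition}\label{prp:short}
Suppose that $R=\lambda^{2\epsilon}r\le1$. The wave $U$ with $f=f^r$ is negligible outside the set
\[
\{|x|\le R,\ |y_j|\le CR^{j-1}\text{ for }j=1,\dots,k\},
\]
which has measure $\lesssim R^{n+Q-d}$.
\end{proposition}
\begin{proof}
We first confine $x$. Split $f^r$ by cutting its $y$-spectrum into cubes of diameter $\lambda$. There are polynomially many pieces, and each is supported in $\{|x|\lesssim1/\lambda\}$. Let $f$ be one of them, and let $\xi^0$ be a point of its spectrum.

Let $v=m_\lambda f$ with $m\in\cM$. By Lemma \ref{lem:comm} and the Leibniz rule,
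\[
\|(-i\partial_y-\xi^0)^\gamma v\|\lesssim\lambda^{|\gamma|+1}\|f\|
\]
for every multi-index $\gamma$. So the part of $v$ with $|\xi-\xi^0|>\lambda^{1+\epsilon}$ is negligible.

By \eqref{eq:spec}, $|\xi^0|_R\ge\lambda^{1+2\epsilon}/2$. Apply Lemma \ref{lem:shell} to $\xi^0$ and $R$. Since $|P_{\xi-\xi^0}(x)|\lesssim|\xi-\xi^0|$ for $|x|\le1$, we obtain
\[
|P_\xi(x)|\gtrsim\lambda^{1+2\epsilon}\qquad\text{if }\rho\le|x|\le2\rho\text{ and }|\xi-\xi^0|\le\lambda^{1+\epsilon}.
\]
Let $\vartheta(x),\vartheta'(x)$ be cutoffs supported in this shell, with $\vartheta'=1$ on $\supp\vartheta$ and $|\nabla\vartheta|\lesssim1/\rho\lesssim\lambda$. By Plancherel's theorem in $y$ and \eqref{eq:ims}, up to negligible terms,
\[
\lambda^{1+2\epsilon}\|\vartheta v\|\lesssim\sum_\alpha\|Z_\alpha(\vartheta v)\|\lesssim\lambda\bigl(\|\vartheta'v\|+\|\vartheta'\lambda^{-2}\opL v\|\bigr).
\]
The function $\lambda^{-2}\opL v$ has the same form as $v$. We can thus iterate with any fixed number of nested cutoffs, gaining $\lambda^{-2\epsilon}$ each time. It follows that $v$ is negligible on $\{\frac54\rho\le|x|\le\frac74\rho\}$. Hence the energy of the wave generated by $f$ is negligible on $\Sigma=\{\frac43\rho\le|x|\le\frac53\rho\}$.

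Apply Lemma \ref{lem:barrier} with a function $\Phi(x)$ equal to $0$ on the inner side of $\Sigma$ and to $2$ on the outer side. The initial condition holds by \eqref{eq:off}, because $\rho\gtrsim\lambda^{2\epsilon-1}$. The energy is therefore negligible on $\{|x|\ge R\}$. Summing over the cubes, we get the same for the wave generated by $f^r$.

We now confine $y_j$. Take $\Sigma=\{|x|\ge R\}$ and
\[
\Phi=\vartheta(x/R)\min\{2,\ c\,(R^{1-j}|y_j|-1)_+\},
\]
where $\vartheta\in C_c^\infty(\fv)$ is nonnegative and equals $1$ on the unit ball. By \eqref{eq:speed}, $\Phi$ satisfies the gradient conditions of Lemma \ref{lem:barrier} if $c$ is small. The function $f^r$ is negligible outside $\{|x|\lesssim1/\lambda,\ |y_j|\le R^{j-1}/2\}$. By \eqref{eq:speed} again, this set has distance $\gtrsim R$ from $\{\Phi>0\}$. So \eqref{eq:off} gives the initial condition, and Lemma \ref{lem:barrier} completes the proof.
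\end{proof}

\subsection{Long times in dimension four}\label{ss:long}

Let $d=4$ and $t\le8T$, where either $T<\infty$, or $T=\infty$ and the abnormal foliation is Riemannian. A wave can now leave any chart, so we unroll $M$ along an abnormal curve.

Let $N$ be the $3$-sphere with its standard contact structure $\cC$, spanned by fields $X_1,X_2$. Fix $o\in N$. Let $\tM=\RR_\theta\times N$, with the product measure and the horizontal frame
\[
\partial_\theta,\ \cos\theta\,X_1+\sin\theta\,X_2\quad\text{(Engel)},\qquad\qquad\partial_\theta,\ X_1,\ X_2\quad\text{(even-contact)}.
\]
Every contact vector field $V$ on $N$ has a lift $\tilde V=V+c_V\partial_\theta$ whose flow preserves the distribution. In the even-contact case $c_V=0$. In the Engel case the lift is given by the action of $V$ on the lines in $\cC$, and $c_V$ is periodic in $\theta$.

\begin{lemma}\label{lem:tube}
There are a constant $C_0$, independent of $T$, and a ball $B\subseteq N$ centred at $o$, with the following property. Let $I=\{\zeta\in\RR:|\zeta|<C_0(8T+5)\}$. For each $z\in M$ there are
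\begin{itemize}
\item an embedding $(\zeta,w)\mapsto(\theta(\zeta,w),w)$ of $I\times B$ into $\tM$, with $\theta(0,o)=0$;
\item a local diffeomorphism $\Pi:I\times B\to M$, with $\Pi(0,o)=z$, which carries the distribution of $\tM$ to $\cD$.
\end{itemize}
Both maps and their local inverses have derivatives bounded uniformly in $z$. For the metric pulled back by $\Pi$, the horizontal gradient of $\zeta$ has norm at most $C_0$.
\end{lemma}
\begin{proof}
Fix an auxiliary Riemannian metric on $M$, and parametrize the leaf through $z$ by arclength $\zeta\in I$. Choose an orthonormal normal frame along the leaf. If $T<\infty$, take it parallel for the normal connection. If $T=\infty$, take the metric bundle-like and the frame invariant under the linear holonomy. The normal exponential map is a local diffeomorphism, with uniform bounds, on a tube of fixed radius in which $|\nabla\zeta|\le2$. This determines $C_0$.

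The nearby leaves are graphs over $I$. Label them by their intersection $w$ with the slice $\{\zeta=0\}$. If $T<\infty$, the coordinates $(\zeta,w)$ satisfy uniform bounds for small $w$, by smooth dependence for ordinary differential equations. If $T=\infty$, geodesics normal to the leaves project to geodesics of the transverse metric \cite[Chapter 3]{Mol}. The normal coordinates are then constant along leaves, and the bounds hold again.

The hyperplane field with characteristic direction $\cK$ is invariant along the leaves and induces a contact structure on the slice. By Darboux's theorem with parameters, we identify the slice near $z$ with $(B,\cC)$, with uniform bounds. In the even-contact case take $\theta=\zeta$.

In the Engel case $\cD$ is spanned by $\partial_\zeta$ and $\cos\theta\,X_1+\sin\theta\,X_2$, for a function $\theta(\zeta,w)$ with bounded derivatives of positive order. After a rotation fixing $o$, we have $\theta(0,o)=0$. Since $\cD+[\cK,\cD]$ has rank $3$ everywhere on the compact manifold $M$, we have $|\partial_\zeta\theta|\gtrsim1$.
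\end{proof}

We regard $I\times B$ as a subset of $\tM$. Using a cutoff, we extend the pulled-back metric and measure from $\{|\zeta|\le C_0(8T+4)\}\times\frac34B$ to $\tM$. The resulting operators $\tilde\opL$ form a bounded family.

Choose coordinates $(x,p,u)$ at $o$ such that $\cC=\ker(du-p\,dx)$ and $\partial_x$ is parallel to $X_1$ at $o$. In the Engel case, let $q$ be the slope $dp/dx$ of $\cos\theta\,X_1+\sin\theta\,X_2$. Then coordinates $(x,y)$ of the Engel group near $(0,o)$ are given by
\[
q=y_1,\qquad p=y_2+xy_1,\qquad u=y_3+xy_2+x^2y_1/2 .
\]
In the even-contact case put $q=\theta=y_1$, $p=y_2$ and $u=y_3+xy_2$. These are again coordinates of the model group, with a change of labelling: $y_1,y_2$ have degree $1$ and $y_3$ has degree $2$. Through $\Pi$ we also obtain a chart of $M$ at $z$.

We say that $f$ has \emph{type} $(\mu_2,\mu_3)$ if
\begin{gather*}
f=\Gamma^2f^*(\lambda x,\lambda y_1,\mu_2y_2,\mu_3y_3),\qquad\Gamma^2=\lambda^2\mu_2\mu_3,\\
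\lambda\lesssim\mu_2\lesssim\lambda^2,\qquad\lambda\lesssim\mu_3\lesssim\lambda\mu_2,
\end{gather*}
where $f^*$ lies in a bounded set of Schwartz functions. In this case $\|f\|+\|Ef\|\lesssim\Gamma$.

The function $\varphi^{1/\lambda}$ is a sum of $O(\log^2\lambda)$ such functions, which we call \emph{pieces}, each satisfying both of the following conditions:
\begin{enumerate}[label=(P\arabic*)]
\item $|\xi_3|\gtrsim\mu_3$ on the $y$-spectrum of $f$, or $\mu_3\simeq\lambda$;
\item $|\xi_2|\gtrsim\mu_2$ on the $y$-spectrum of $f$, or $\mu_2^2\lesssim\lambda\mu_3$.
\end{enumerate}
In the even-contact case the $f^r$ themselves will do, with $\mu_2=\lambda$ and $\mu_3=\lambda/r$. In the Engel case the last $f^r$ has type $(\lambda,\lambda)$. For the others, pass from $\varphi^r$ to $\varphi^{2r}$ by changing the scale of $y_2$ first and that of $y_3$ next. The second difference is a piece with $\mu_2=\lambda/r$ and $\mu_3=\lambda/r^2$. The first has $|\xi_2|\gtrsim\lambda/r$ on its spectrum, and we decompose it dyadically in $\xi_3$, from $\lambda/r^2$ down to $\lambda$.

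Near $o$, the contact field with generating function $h$ is
\[
V_h=-h_p\partial_x+(h_x+ph_u)\partial_p+(h-ph_p)\partial_u .
\]
By cutting off $h$ we extend such fields to $N$. Let $W_3$ and $W_2$ be extensions of $V_1=\partial_u$ and $V_x=\partial_p+x\partial_u$. Their lifts equal $\partial_{y_3}$ and $\partial_{y_2}$ on $\supp\chi$.

Let $\fs$ be the space of contact fields with $h(o)=h_x(o)=0$, and let $\cE$ be the $C^\infty(N)$-module that it generates. Extend $u$ to a smooth function on $N$. Let $\varpi_0\in C^\infty(N)$ equal $x^2+p^2+u^2$ near $o$ and be positive away from $o$.

\begin{lemma}\label{lem:module}
The fields $\varpi_0W_2$, $\varpi_0^2W_3$ and $uW_3$ belong to $\cE$.
\end{lemma}
\begin{proof}
By a partition of unity, the question is local. Away from $o$, the elements of $\fs$ span the tangent bundle. Near $o$, the module $\cE$ contains
\begin{gather*}
\partial_x=-V_p,\qquad p\partial_p=V_{xp}+x\partial_x,\qquad u\partial_u=V_u-p\partial_p,\qquad p^2\partial_u=-V_{p^2}-2p\partial_x,\\
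x^2\partial_p=V_{x^3}-xV_{x^2},\qquad x^3\partial_u=V_{x^3}-3x^2\partial_p,\qquad u\partial_p=V_{xu}-xV_u .
\end{gather*}
The three fields in the statement are combinations of these.
\end{proof}

\begin{lemma}\label{lem:static}
Let $W$ be a contact field and let $\varpi\in C^\infty(N)$, with $\varpi W\in\cE$. If $f$ has type $(\mu_2,\mu_3)$ and $m\in\cM$, then, for every $j$,
\[
\|\varpi^j\,m(\tilde\opL^{1/2}/\lambda)\,\tilde W^j(\chi f)\|\lesssim\Lambda^{j+1}\Gamma .
\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:initial}
\|\tilde V_1\cdots\tilde V_l(\chi f)\|\lesssim\lambda^l\Gamma\qquad\text{for }V_1,\dots,V_l\in\fs .
\end{equation}
The restrictions on $\mu_2,\mu_3$ imply that the change of variables from $(\lambda x,\lambda y_1,\mu_2y_2,\mu_3y_3)$ to $(\lambda x,\lambda q,\mu_2p,\mu_3u)$ is polynomial with bounded coefficients, and so is its inverse. Hence $\Gamma^{-2}f$, as a function of the latter variables, lies in a bounded set of Schwartz functions.

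If $V\in\fs$, its $\partial_p$-coefficient lies in the ideal $(x,p,u)$, and its $\partial_u$-coefficient lies in the ideal $(u,x^2,xp,p^2)$. Recall that $\lambda\lesssim\mu_2\lesssim\lambda^2$ and $\lambda\lesssim\mu_3\lesssim\lambda^3$. So, in the rescaled variables, the coefficients of $\lambda^{-1}\tilde V$ and all their derivatives have at most quadratic growth on $\supp\chi$, with uniform constants. This proves \eqref{eq:initial}.

Write $S=m(\tilde\opL^{1/2}/\lambda)$. The operator $S\tilde W^j$ is a linear combination of the operators $\tilde W^i\ad_{\tilde W}^{j-i}(S)$ with $0\le i\le j$. The identity
\[
\varpi^{i+1}\tilde W^{i+1}=(\varpi\tilde W-i\,W\varpi)\,\varpi^i\tilde W^i
\]
shows that $\varpi^i\tilde W^i$ is a polynomial of degree $i$ in $\varpi\tilde W$. By hypothesis, $\varpi\tilde W$ is a combination of $\partial_\theta$ and of finitely many lifts of elements of $\fs$, with smooth periodic coefficients. Moreover the commutators $[\tilde V,Z_\alpha]$ are horizontal.

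Therefore $\varpi^i\tilde W^i$ is a combination, with bounded coefficients, of words $Z^I\tilde V_1\cdots\tilde V_l$, where $V_1,\dots,V_l\in\fs$ and $|I|+l\le i$. Commute $\tilde V_1,\dots,\tilde V_l$ through $\ad_{\tilde W}^{j-i}(S)$ by the Leibniz rule. Since $\lambda\lesssim\Lambda$, Lemma \ref{lem:comm} and \eqref{eq:initial} give the result.
\end{proof}

\begin{proposition}\label{prp:long}
Let $f$ be a piece with $\max\{\mu_2,\mu_3\}\ge\Lambda^{1+2\epsilon}$. There is a subset of $M$ of measure $\lesssim t\Lambda^{2+2\epsilon}/(\mu_2\mu_3)$ outside which $U(\sigma)=\cos(\sigma\sqrt\opL)\psi_\lambda(\chi f)$ is negligible for all $|\sigma|\le t$.
\end{proposition}
\begin{proof}
We begin on $\tM$. Put $\kappa_i=\Lambda^{1+\epsilon}/\mu_i$ and $v=m(\tilde\opL^{1/2}/\lambda)(\chi f)$, where $m\in\cM$. Suppose that $|\xi_i|\gtrsim\mu_i$ on the spectrum of $f$. Then, for every $j$, we can write $f=\mu_i^{-j}\partial_{y_i}^jf_j$ with $f_j$ of the same type. Up to a negligible term, $\chi f=\mu_i^{-j}\tilde W_i^j(\chi f_j)$. By Lemma \ref{lem:static}, $v$ is negligible on $\{|\varpi|>\kappa_i\}$ whenever $\varpi W_i\in\cE$.

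Together with Lemma \ref{lem:module}, this shows that $v$ is negligible outside $\RR\times\Omega$, where
\[
\Omega=\{|u|\le\kappa_3,\ \varpi_0^2\le\kappa_3,\ \varpi_0\le C\kappa_2\}\subseteq N .
\]
Indeed, under the second alternative of (P1) the first two conditions are void. Under the second alternative of (P2) we have $\kappa_3\lesssim\kappa_2^2$, so the third condition follows from the second. Since $\min\{\kappa_2,\kappa_3\}\le\Lambda^{-\epsilon}$, the set $\Omega$ is contained in $\frac14B$ and has measure $\lesssim\kappa_2\kappa_3$.

Let $\tilde U$ be the wave generated by $\chi f$ on $\tM$. By \eqref{eq:ims}, its energy is negligible on $\Sigma=\RR\times(N\setminus\frac12B)$. Apply Lemma \ref{lem:barrier} with
\[
\Phi=\vartheta(w)\min\{t+1,\ (|\zeta|/C_0-1)_+\}.
\]
Here $\vartheta\ge0$ is supported in $\frac34B$ and equals $1$ on $\frac12B$, and the minimum is read as $t+1$ outside $I\times B$. The initial condition follows from \eqref{eq:off}. We conclude that the energy is negligible outside $\{|\zeta|\le C_0(t+2)\}\times\frac12B$.

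Let $\vartheta'$ be a cutoff equal to $1$ on this set and supported in $\{|\zeta|\le C_0(t+3)\}\times\frac34B$. Let $\Pi_*$ denote summation over the preimages under $\Pi$. On functions supported in $\supp\vartheta'$, the map $\Pi_*$ intertwines $\tilde\opL$ and $\opL$. Its $L^2$ norm is $O(t^{1/2})$, because each point has $O(t)$ preimages there.

Since $[\tilde\opL,\vartheta']\tilde U$ is negligible, $\Pi_*(\vartheta'\tilde U)$ solves the wave equation on $M$ up to a negligible error. Its initial velocity is zero. Its initial value differs negligibly from $U(0)$, as one sees by truncating $\hat\psi$ to $[-\lambda^{1/2},\lambda^{1/2}]$ and using finite propagation speed. By Duhamel's formula, $U-\Pi_*(\vartheta'\tilde U)$ is negligible. The required set is $\Pi(\{|\zeta|\le C_0(t+3)\}\times\Omega)$.
\end{proof}

\section{A Plancherel-type estimate}\label{s:planch}

For a left-invariant operator, homogeneity expresses $L^2$ norms of kernels through the $L^2$ norm of the multiplier. The following substitute allows variable coefficients.

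\begin{proposition}\label{prp:planch}
Suppose that $\opL$ has the form \eqref{eq:form} in a chart about $0\in G$. Let $f$ be smooth and supported in a small neighbourhood of $0$, which depends only on the bounds for $g$ and $\omega$. Put $\|f\|_E=\|f\|+\|Ef\|$. Then
\begin{equation}\label{eq:cluster}
\|\mathbf 1_{[\nu,\nu+1]}(\sqrt\opL)f\|\lesssim\nu^{-1/2}\|f\|_E\qquad(\nu\ge1).
\end{equation}
Consequently, if $\lambda$ is large and $F$ is even with $\supp\hat F\subseteq[-\lambda t,\lambda t]$, then
\begin{equation}\label{eq:planch}
\|(\psi F)_\lambda f\|\lesssim(1+t)^{1/2}\|F\|_2\|f\|_E .
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $f$ is real. Put $\tilde g=g(0)+(\chi\circ\delta_{1/\kappa})(g-g(0))$. Then $\tilde g-g(0)$, $E\tilde g$ and $E^2\tilde g$ are $O(\kappa)$. Fix a small $\kappa$, and require $f$ to be supported well inside the region where $\tilde g=g$.

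On $L^2(G)$ consider $H=\nu^{-2}\sum Z_\alpha^*\tilde g_{\alpha\beta}Z_\beta$ and the skew-adjoint operator $A=E+Q/2$. Since $[Z_\alpha,A]=Z_\alpha$, the commutators $H'=[H,A]$ and $H''=[H',A]$ have the same form as $H$, with coefficients $(2-E)\tilde g$ and $(2-E)^2\tilde g$. Hence $H'\ge H$, and the forms of $H'$ and $H''$ are bounded by a multiple of that of $H$.

For $0\le\tau\le1$ let $D_\tau=H-1-i/\nu-i\tau H'$. The real and imaginary parts of $\langle D_\tau v,v\rangle$ give
\begin{equation}\label{eq:coerc}
\nu^{-1}\|v\|^2+\tau\langle Hv,v\rangle\le|\langle D_\tau v,v\rangle|,\qquad\bigl|\langle Hv,v\rangle-\|v\|^2\bigr|\le|\langle D_\tau v,v\rangle| .
\end{equation}
By the Lax--Milgram theorem, $D_\tau$ is an isomorphism from the form domain of $H$ to its dual. Put $v_\tau=D_\tau^{-1}f$ and $\gamma(\tau)=\int v_\tau f$. By \eqref{eq:coerc},
\[
\|v_\tau\|^2+\langle Hv_\tau,v_\tau\rangle\le3|\gamma(\tau)|/\tau\quad(\tau>0),\qquad\|v_0\|^2\le\nu|\gamma(0)|.
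\]
In particular $|\gamma(1)|\le3\|f\|^2$.

The operator $D_\tau$ is symmetric for the bilinear pairing, so $\gamma'(\tau)=i\int(H'v_\tau)v_\tau$. Differentiating the identity
\[
\int f\,(e^{-aA}D_\tau e^{aA})^{-1}f=\int(e^{aA}f)\,D_\tau^{-1}e^{aA}f
\]
at $a=0$, we obtain $\int((H'-i\tau H'')v_\tau)v_\tau=-2\int v_\tau Af$. Therefore
\[
|\gamma'(\tau)|\lesssim\|Af\|\,(|\gamma(\tau)|/\tau)^{1/2}+|\gamma(\tau)|\lesssim\tau^{-1/2}\bigl(\|Af\|^2+|\gamma(\tau)|\bigr).
\]
Gronwall's inequality gives $|\gamma(0)|\lesssim\|f\|_E^2$, whence $\|v_0\|\lesssim\nu^{1/2}\|f\|_E$.

Now let $h$ be a real unit vector in the range of $\mathbf 1_{[\nu,\nu+1]}(\sqrt\opL)$. Then $\|Z_\alpha h\|\lesssim\nu$ and $\|(\opL-\nu^2)h\|\lesssim\nu$. Let $\vartheta$ be a fixed cutoff equal to $1$ on $\supp f$ and supported where $\tilde g=g$. The operator $\nu^2H\vartheta\omega-\vartheta\omega\opL$ has order one in the $Z_\alpha$, with bounded coefficients. So $\|D_0(\vartheta\omega h)\|\lesssim\nu^{-1}$, and
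\[
|\langle f,h\rangle|=\Bigl|\int v_0\,D_0(\vartheta\omega h)\Bigr|\lesssim\nu^{-1/2}\|f\|_E .
\]
This proves \eqref{eq:cluster}. To obtain \eqref{eq:planch}, sum over the integers $\nu\simeq\lambda$, using
\[
\sum_\nu\sup_{[\nu/\lambda,(\nu+1)/\lambda]}|F|^2\le\lambda\|F\|_2^2+2\|F\|_2\|F'\|_2\le\lambda(1+2t)\|F\|_2^2 .\qedhere
\]
\end{proof}

\section{The multiplier theorem}\label{s:mult}

Suppose that $M$ is compact and locally isomorphic to $G$. There is $t_0>0$ with the following property for $t\le t_0$. In the chart at $z$, composed with $\delta_t$, the operator $t^2\opL$ agrees with a member of a bounded family on $G$, on a fixed ball containing all points at distance at most $2$ from $\supp\chi$. This follows by cutting off $g\circ\delta_t-g(0)$ and $\omega\circ\delta_t-\omega(0)$. For a left-invariant operator on $G$ the same holds with $t_0=\infty$.

We treat the three theorems together. We set $T=\infty$ for Theorems \ref{thm:main} and \ref{thm:jet}(b), and $T=t_0/8$ for Theorem \ref{thm:jet}(a). For Theorem \ref{thm:finite}, $T$ is the given number.

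\begin{proposition}\label{prp:single}
Let $\Lambda\ge1$ and $t=\Lambda/\lambda\le8T$. Let $F$ be an even Schwartz function with $\|F\|_2\le1$ and $\supp\hat F\subseteq[-\Lambda,\Lambda]$. Suppose that every Schwartz seminorm of $(1-\psi)F$ is negligible. Then, for all $\epsilon>0$,
\[
\|F_\lambda\|_{1\to1}\lesssim\Lambda^{d/2+\epsilon}\|F\|_2+\Lambda^{-1}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:schw}, we may assume that $\Lambda$ is large, and we may interchange $F_\lambda$ and $(\psi F)_\lambda$ in $L^1$ estimates. It suffices to obtain the exponent $d/2+C\epsilon$. We use Lemma \ref{lem:test} and the formula
\begin{equation}\label{eq:wave}
(\psi F)_\lambda f=\frac1{2\pi}\int_{-\Lambda}^{\Lambda}\hat F(\sigma)\cos(\sigma\sqrt\opL/\lambda)\psi_\lambda f\,d\sigma .
\end{equation}

Suppose first that $t\le t_0$. After rescaling we have $t=1$ and $\lambda=\Lambda$, and we must estimate $\|F_\lambda(\chi\varphi^{1/\lambda})\|_1$. By finite propagation speed, this function is supported in a fixed ball and can be computed with the operator on $G$. There it differs negligibly in $L^2$ from $\sum_r(\psi F)_\lambda f^r$.

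Since $(1-\chi)f^r$ is negligible, \eqref{eq:size} and \eqref{eq:planch} give, up to a negligible term,
\[
\|(\psi F)_\lambda f^r\|\lesssim\lambda^{d/2}r^{(d-Q)/2}\|F\|_2 .
\]
If $r>\lambda^{-2\epsilon}$, this bounds the $L^1$ norm on the fixed ball by $\lambda^{d/2+C\epsilon}\|F\|_2$. If $r\le\lambda^{-2\epsilon}$, then Proposition \ref{prp:short}, \eqref{eq:wave} and the Cauchy--Schwarz inequality bound it by
\[
(\lambda^{2\epsilon}r)^{(n+Q-d)/2}\,\lambda^{d/2}r^{(d-Q)/2}\|F\|_2\le\lambda^{d/2+C\epsilon}\|F\|_2,
\]
again up to a negligible term. It remains to sum over the $O(\log\lambda)$ values of $r$.

Suppose now that $t>t_0$, so that $M$ is compact and $d=4$. If $\Lambda\ge\lambda^3$, we use \eqref{eq:12} with $Q\le7$ and $\|F\|_\infty\lesssim\Lambda^{1/2}\|F\|_2$, and obtain the bound $\Lambda^{5/3}\|F\|_2$. Otherwise we are in the setting of Section \ref{ss:long}. For each of the $O(\log^2\lambda)$ pieces $f$, \eqref{eq:planch} gives
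\[
\|(\psi F)_\lambda(\chi f)\|\lesssim(t\lambda^2\mu_2\mu_3)^{1/2}\|F\|_2 .
\]
If $\mu_2,\mu_3\le\Lambda^{1+2\epsilon}$, this is $\lesssim\Lambda^{2+2\epsilon}\|F\|_2$, and it controls the $L^1$ norm because $M$ is compact. In the remaining case, Proposition \ref{prp:long} and \eqref{eq:wave} bound the $L^1$ norm, up to a negligible term, by
\[
\Bigl(\frac{t\Lambda^{2+2\epsilon}}{\mu_2\mu_3}\Bigr)^{1/2}(t\lambda^2\mu_2\mu_3)^{1/2}\|F\|_2=\Lambda^{2+\epsilon}\|F\|_2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:finite} and \ref{thm:jet}]
All multipliers are extended evenly. Let $F_0$ be continuous and supported in $\{1/4\le|\tau|\le1\}$, with $\|F_0\|_{L^2_s}\le1$. Use a smooth dyadic partition of unity on the Fourier side to write $F_0=\sum_{\ell\ge0}F^\ell$. The series converges uniformly. The Fourier transform of $F^\ell$ is supported in $\{|\sigma|\le2^\ell\}$, and also in $\{|\sigma|\ge2^{\ell-2}\}$ if $\ell\ge1$. We have $\|F^\ell\|_2\lesssim2^{-\ell s}$, and $(1-\psi)F^\ell$ is negligible in the Schwartz space, with $\Lambda=2^\ell$. Proposition \ref{prp:single} therefore gives, for some $\epsilon_0>0$,
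\begin{equation}\label{eq:ell}
\|F^\ell(\sqrt\opL/\lambda)\|_{1\to1}\lesssim2^{-\ell\epsilon_0}\qquad\text{if }2^\ell\le8\lambda T .
\end{equation}
If $T=\infty$, summation over $\ell$ proves (i).

We turn to \eqref{eq:mh}, whose right-hand side we normalize to $1$. It controls $\sup|F|$, and different choices of $\eta$ give equivalent conditions. So we may assume that $\supp\eta\subseteq(1/4,1)$ and $\sum_{i\in\mathbb Z}\eta(2^{-i}\tau)=1$ for $\tau>0$. For $\lambda=2^i$ put $F_0(\tau)=\eta(|\tau|)F(\lambda\tau)$, and let $K_i$ be the kernel of $F_0(\sqrt\opL/\lambda)$.

We claim that \eqref{eq:ell} holds for all $\ell$, even if $T<\infty$. In that case $F(\lambda\,\cdot)$ has spectrum in $[-\lambda T,\lambda T]$. When $|\sigma|\ge2\lambda T$, the frequencies of $\eta(|\cdot|)$ below $|\sigma|/4$ do not contribute to $\hat F_0(\sigma)$. Hence $|\hat F_0(\sigma)|\lesssim_K(1+|\sigma|)^{-K}$ in this range. The same holds for the derivatives of $\hat F_0$, on replacing $\eta(|\tau|)$ by $\tau^j\eta(|\tau|)$. So $F^\ell$ is negligible in the Schwartz space for $2^\ell>8\lambda T$, and the claim follows from \eqref{eq:schw}.

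The kernel of $F^\ell(\sqrt\opL/\lambda)$ is supported in $\{\varrho\le2^\ell/\lambda\}$. Thus \eqref{eq:ell} yields
\[
\sup_z\int_{\varrho(\cdot,z)\ge r}|K_i(\cdot,z)|\lesssim(1+2^ir)^{-\epsilon_0}\qquad(r\ge0).
\]
The case $r=0$ and \eqref{eq:lip} give $\|K_i(\cdot,z)-K_i(\cdot,z')\|_1\lesssim2^i\varrho(z,z')$. With $r=\varrho(z,z')$, it follows that
\[
\sum_i\int_{\varrho(\cdot,z)\ge2r}|K_i(\cdot,z)-K_i(\cdot,z')|\lesssim\sum_i\min\{2^ir,(2^ir)^{-\epsilon_0}\}\lesssim1 .
\]
By the Calder\'on--Zygmund theorem on spaces of homogeneous type \cite{CW}, the finite sums of the operators with kernels $K_i$ are uniformly of weak type $(1,1)$. These sums converge strongly on $L^2$ to $F(\sqrt\opL)$ minus $F(0)$ times the projection onto $\ker\opL$. That projection is zero on $G$, and is the averaging operator on compact $M$. This proves \eqref{eq:mh}. The $L^p$ bounds follow by interpolation and duality.

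Finally let $T=\infty$, and let $\operatorname{Re}\delta>(d-1)/2$. The function $(1-\tau^2)_+^\delta$ is the sum of an even function in $C_c^\infty$ and of a function supported in $\{1/4\le|\tau|\le1\}$. The latter belongs to $L^2_s$ for some $s>d/2$. For fixed $\operatorname{Re}\delta$, the relevant norms of both grow polynomially in $\operatorname{Im}\delta$. So \eqref{eq:schw} and (i) give uniform bounds on $L^1$ and, by duality, on $L^\infty$. Analytic interpolation with the $L^2$ bound for $\operatorname{Re}\delta\ge0$ proves (iii).
\end{proof}

\end{document}
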